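\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Y{{\mathcal Y}}
\def\K{{\mathcal K}}
\def\D{{\mathcal D}}
\def\tg{\tilde\gamma}

\begin{document}
\title[Peakon resolution for the radial Euler-Poincar\'e equation]{A Liouville property with application to peakon resolution for the radial Euler-Poincar\'e equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth radial solutions with outward momentum of the Euler-Poincar\'e (EPDiff) equation on $\R^d$, $d\ge2$. We prove a Liouville property: such a solution vanishes if it leaves no energy behind. Combining it with a family of Lyapunov functionals, we show that every nonzero solution splits in $H^1$ into an infinite train of expanding spherical peakons, with no radiation. There is no smallness assumption. We also obtain the orbital and asymptotic stability of spherical peakons in this class.
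\end{abstract}
\maketitle

\section{Introduction}
The Euler-Poincar\'e equation, also called EPDiff,
\begin{equation}\label{EP}
m_t+(u\cdot\nabla)m+(\nabla u)^Tm+(\operatorname{div}u)\,m=0,\qquad m=u-\Delta u,
\end{equation}
where $u=u(t,X)\in\R^d$ and $X\in\R^d$, is the geodesic equation of the right invariant $H^1$ metric on the diffeomorphisms of $\R^d$ (see \cite{HMR}, \cite{HM}). For $d=1$ it is the completely integrable Camassa-Holm equation (C-H) of \cite{CH}. For $d\ge2$, which we assume from now on, no integrable structure is known. Smooth solutions conserve the energy
$$
\|u\|^2=\frac1{|{\mathbb S}^{d-1}|}\int_{\R^d}\bigl(|u|^2+|\nabla u|^2\bigr)\,dX .
$$
For radial fields $u=v(t,r)X/r$, $m=\mu(t,r)X/r$, $r=|X|$, the equation reads
\begin{equation}\label{rad}
\mu_t+v\mu_r+2v_r\mu+\frac{d-1}{r}v\mu=0,\qquad
\mu=v-v_{rr}-\frac{d-1}{r}v_r+\frac{d-1}{r^2}v .
\end{equation}

Equation \eqref{EP} has peaked solutions whose momentum is carried by a sphere. Let $\nu=d/2$, let $I_\nu,K_\nu$ be the modified Bessel functions, and set
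$$
w(r)=r^{1-\nu}\sqrt{I_\nu(r)K_\nu(r)},\qquad \theta(r)=\frac12\log\frac{I_\nu(r)}{K_\nu(r)},\qquad
\Phi_R(X)=w(r)\,e^{-|\theta(r)-\theta(R)|}\,\frac Xr .
$$
Then $\|\Phi_R\|=1$, and the \emph{spherical peakons} are the fields $c\,\Phi_{R(t)}$ with $\dot R=c\,w(R)$ (see \cite{HPS} for $d=2$). For $c>0$ their radius grows like $t^{2/(d+1)}$.

Simulations indicate that singular waves of this kind emerge from smooth data and govern the dynamics (\cite{HS}, \cite{HM}). In particular Holm, Putkaradze and Stechmann \cite[Section 5.1]{HPS} found numerically that confined radial data split into a train of peakons arranged by height, and they asked for the number and the speeds of the peakons that emerge. For $d=1$, such a decomposition was proved by Eckhardt and Teschl \cite{ET} by inverse spectral theory. For $d\ge2$, rigorous work has concentrated on the Cauchy problem and on breakdown. Chae and Liu \cite{ChL} constructed local classical solutions. Li, Yu and Zhai \cite{LYZ} showed that radial solutions may blow up, and that they are global if the momentum points outward. For global solutions they proved that the potential of $m$ at the origin tends to zero, and they raised the question of the long time behavior. Further blow-up results can be found in \cite{BPV} and \cite{LYZh}. We know of no result, for $d\ge2$, on the shape of a global solution at large times or on the stability of spherical peakons.

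Our starting point is the proof by Molinet \cite{Mol} of the asymptotic stability of the C-H peakon, which does not use inverse scattering (see also \cite{Mol2}). Following Martel and Merle \cite{MM}, it reduces the problem to a Liouville property, and it derives this property from the transport of the momentum: a nonnegative momentum stays on characteristics, and its mass crosses a characteristic in one direction only, at a rate proportional to $u^2-u_x^2$. This rate vanishes identically only for a peakon. We use the same mechanism to prove the two rigidity results of Section \ref{sec4}.

To treat large data we need a second ingredient. A change of variables turns \eqref{rad} into C-H with a decreasing coefficient that accounts for the curvature of the spheres. We show that, because of this coefficient, a whole one-parameter family of conserved quantities of C-H becomes a family of Lyapunov functionals, whose dissipation vanishes only on peakons. The quantities themselves come from the classical Riccati equation of C-H (see \cite{FS}), and our handling of their densities is inspired by the work of Killip and Vi\c san \cite{KV} on KdV. The computation of moments in Subsection \ref{speeds} is in the spirit of the propagation estimates of $N$-body scattering \cite{Der}.

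We work in the following class.

\begin{definition}
Fix an integer $s>\frac d2+3$. We denote by $Y_+$ the set of radial fields $u_0\in H^s(\R^d;\R^d)$ whose momentum points outward, that is, $X\cdot(u_0-\Delta u_0)\ge0$.
\end{definition}

Each $u_0\in Y_+$ generates a unique solution $u\in C(\R_+;H^s)$ of \eqref{EP} (Proposition \ref{WP}).

\begin{theorem}\label{liouville}
Let $u_0\in Y_+$. Assume that for some $\vartheta>0$,
$$
\lim_{t\to+\infty}\|u(t)\|_{H^1(|X|<\vartheta\,t^{2/(d+1)})}=0 .
$$
Then $u\equiv0$.
\end{theorem}

Our main result is the resolution into spherical peakons.

\begin{theorem}\label{main}
Let $u_0\in Y_+\setminus\{0\}$. There exist an infinite sequence $c_1\ge c_2\ge\dots>0$ with $\sum_jc_j^2=\|u_0\|^2$, and continuous functions $r_1(t)>r_2(t)>\dots>0$, such that for every $j\ge1$, as $t\to+\infty$,
\begin{equation}\label{radii}
r_j(t)\sim\Bigl(\frac{(d+1)\,c_j\,t}{2\sqrt2}\Bigr)^{\frac2{d+1}},\qquad r_j(t)-r_{j+1}(t)\to+\infty,
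\end{equation}
and for every $N\ge1$,
\begin{equation}\label{res}
\lim_{t\to+\infty}\Bigl\|u(t)-\sum_{j=1}^Nc_j\Phi_{r_j(t)}\Bigr\|^2=\sum_{j>N}c_j^2 .
\end{equation}
In particular, for some $N(t)\to\infty$,
$$
u(t)-\sum_{j=1}^{N(t)}c_j\Phi_{r_j(t)}\longrightarrow0\quad\text{in }H^1(\R^d).
$$
\end{theorem}

\begin{remark}
No decay is required beyond $u_0\in H^s$, and the total momentum may be infinite. The sign condition cannot simply be dropped, since classical solutions may then blow up \cite{LYZ}. We do not treat non radial data or solutions continued after breakdown. We give no formula for the $c_j$ in terms of $u_0$, and we do not exclude that some of them coincide.
\end{remark}

\begin{remark}
By \eqref{res}, the momentum concentrates on the spheres $|X|=r_j(t)$. Hence $\|u(t)\|_{H^2}\to+\infty$ for every nonzero $u_0\in Y_+$.
\end{remark}

The same tools give the stability of spherical peakons, uniformly with respect to their initial radius.

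\begin{theorem}\label{stab}
There exist $\eta_0,C>0$, depending only on $d$, with the following property. If $c,R>0$, $0<\eta\le\eta_0$ and $u_0\in Y_+$ satisfies $\|u_0-c\,\Phi_R\|\le\eta c$, then
$$
\sup_{t\ge0}\inf_{R'>0}\|u(t)-c\,\Phi_{R'}\|\le C\eta^{1/4}c .
$$
Moreover, in the notation of Theorem \ref{main}, $|c_1-c|\le C\eta c$ and
$$
\lim_{t\to+\infty}\|u(t)-c_1\Phi_{r_1(t)}\|_{H^1(|X|>r_1(t)/2)}=0 .
$$
\end{theorem}

Section \ref{sec2} contains the reduction to the line and the global theory, and Section \ref{sec3} the monotonicity results. The Liouville properties are proved in Section \ref{sec4}. Theorems \ref{main} and \ref{stab} are proved in Sections \ref{sec5} and \ref{sec6}. Two computations are deferred to the appendix.

\section{Reduction to the line and global well-posedness}\label{sec2}
We set $a=(d-1)/2$. In Sections \ref{sec2} to \ref{sec5}, constants may depend on $d$, on $u_0$ and on the parameter $\lambda$ introduced below, but not on $t$.

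\subsection{A Camassa-Holm equation with a variable coefficient}
The map $\theta$ is a diffeomorphism from $]0,+\infty[$ onto $\R$, and the Wronskian of the Bessel functions gives $\theta'=(2rI_\nu K_\nu)^{-1}=(2r^{d-1}w^2)^{-1}$. We define $x$, $U$, $y$ and $\kappa$ by
\begin{equation}\label{change}
x=\theta(r),\qquad v=wU,\qquad y\,dx=w\mu\,r^{d-1}dr,\qquad \kappa(x)=w(r)\theta'(r).
\end{equation}
The second equation of \eqref{rad} gives
$$
r^{d-1}w\mu=-(r^{d-1}w^2U_r)_r+VU=-\tfrac12\theta'U_{xx}+VU
$$
for some function $V(r)$. Since $v=we^{\theta}=r^{1-\nu}I_\nu$ has zero momentum, $V=\theta'/2$. The first equation of \eqref{rad} gives, for $p=w\mu r^{d-1}$, the identity $p_t+(vp)_r+wU_r\,p=0$. Therefore \eqref{rad} becomes
\begin{equation}\label{eq}
y_t+(\kappa Uy)_x+\kappa U_xy=0,\qquad U-U_{xx}=2y,\qquad x\in\R .
\end{equation}
For constant $\kappa$ this is C-H. Note that $\lambda y(\lambda t,x)$ is again a solution for every $\lambda>0$. Moreover
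\begin{equation}\label{iso}
\|u\|^2=\int_0^\infty v\mu\,r^{d-1}dr=\int_\R Uy\,dx=\tfrac12\|U\|_{H^1(\R)}^2 .
\end{equation}
By density, the linear map $U\mapsto u$ is defined on $H^1(\R)$ and satisfies $\|u\|^2=\frac12\|U\|_{H^1}^2$. It sends $e^{-|\cdot-\theta(R)|}$ to $\Phi_R$. Applying it to products with cut-off functions we get, for $R\ge2$,
\begin{equation}\label{isoloc}
\|U\|_{H^1(x<\theta(R))}\le C\|u\|_{H^1(|X|<R+1)},\qquad
\|u\|_{H^1(|X|>R)}\le C\|U\|_{H^1(x>\theta(R-1))}.
\end{equation}
The properties of $\kappa$ that we need are the following (see Appendix \ref{app1}).

\begin{lemma}\label{kappa}
We have $-\kappa<\kappa'<0$ on $\R$. The increasing function $e^x\kappa(x)$ has a limit $\kappa_0>0$ at $-\infty$, and $\kappa'/\kappa\to-1$ there. As $r\to+\infty$,
$$
\theta'(r)\to1,\qquad \kappa(x)\sim x^{-a}/\sqrt2,\qquad \kappa'(x)/\kappa(x)\sim-a/x .
$$
\end{lemma}

It follows that $Z(x)=\int_{-\infty}^xdx'/\kappa(x')$ is finite, and that
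\begin{equation}\label{Z}
Z(\theta(r))\sim\frac{2\sqrt2}{d+1}\,r^{\frac{d+1}2}\ \text{ as }r\to+\infty,\qquad
|\kappa'|\ge\frac{1}{C(1+Z)}\ \text{ on }\R .
\end{equation}
A spherical peakon corresponds to $y=c\,\delta_{\xi(t)}$ with $\frac d{dt}Z(\xi(t))=c$.

\subsection{Nonnegative momenta}
Let $\Y$ be the set of nonnegative Radon measures $y$ on $\R$ such that $U=e^{-|\cdot|}\ast y$ belongs to $H^1(\R)$. We write
$$
\K f(x)=\int_{-\infty}^xe^{x'-x}f(x')\,dx',\qquad \K^*f(x)=\int_x^{+\infty}e^{x-x'}f(x')\,dx',
$$
and for $y\in\Y$ we set $A=\K y\ge0$ and $B=\K^*y\ge0$. Then
\begin{equation}\label{AB}
U=A+B,\quad U_x=B-A,\quad A_x=y-A,\quad B_x=B-y,\quad U=2\K^*A .
\end{equation}
In particular $|U_x|\le U$ and $4AB=U^2-U_x^2$. The energy satisfies
$$
E(y):=\tfrac12\|U\|^2_{H^1}=\int U\,dy=2\int A^2=2\int B^2,\qquad U\le\sqrt{E(y)} .
$$
Note that $AB=0$ a.e. if and only if the support of $y$ has at most one point.

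The next proposition is essentially contained in \cite{LYZ}. We include a proof, since our hypotheses are slightly different and we need the bound \eqref{ole}.

\begin{proposition}\label{WP}
Let $u_0\in Y_+$. Then \eqref{EP} has a unique solution $u\in C(\R_+;H^s)$ with $u(0)=u_0$, and $u(t)\in Y_+$ for all $t\geq0$. The associated function $y\ge0$ is of class $C^1$ and belongs to $C(\R_+;H^1)\cap C^1(\R_+;L^2)$. Moreover $y(t)\in\Y$, $E(y(t))=E:=\|u_0\|^2$, and
\begin{equation}\label{ole}
U(t,x)\le\min\Bigl(\sqrt E,\frac{Ce^x}{1+t}\Bigr),\qquad \kappa U\le C .
\end{equation}
\end{proposition}

\begin{proof}
By \cite{ChL}, there is a unique maximal solution $u\in C([0,T^*[;H^s)$, and $T^*<\infty$ implies $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=\infty$. It is radial by uniqueness. Since $s-3>d/2$, the momentum $m$ and its first derivatives in $(t,X)$ are continuous in time with values in $L^2\cap C_b$. We have $y=2r^{2d-2}w^3\mu$. The factor in front of $\mu$ behaves like $r^{\nu+1}$ at $0$ and like $r^a$ at infinity, while $e^x$ behaves like $r^\nu$ at $0$. This gives the regularity of $y$ and shows that $e^{-x}y(t)\in L^1$. The function $U=v/w$ is bounded, so $U=e^{-|\cdot|}\ast y$.

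The characteristics $\dot q=\kappa(q)U(t,q)$ are the images under $\theta$ of the radial trajectories of $u$. Along them $\dot y=-(2\kappa U_x+\kappa'U)y$. Hence the sign and the support of $y$ are transported.

Let $b=e^{-x}B=\int_x^\infty e^{-x'}y\,dx'$. Using \eqref{eq} and integrating by parts twice, we find
$$
b_t+\kappa Ub_x=\int_x^\infty e^{x'}\kappa\,(b^2)_x\,dx'=-e^x\kappa\,b^2-\int_x^\infty(e^{x'}\kappa)'\,b^2\,dx'\le-\kappa_0b^2 .
$$
Thus $b\le C/(1+t)$. Since $U\le e^x\sup b$, this gives the first bound in \eqref{ole}, and the second follows from Lemma \ref{kappa}. Finally $v_r=w'U+\kappa U_x$ and $|w'|\le C(1+1/r)w$, while $we^\theta\le Cr$ for $r\le1$ and $w\le C$ for $r\ge1$. So $|v_r|+v/r$ is bounded, and $T^*=\infty$.
\end{proof}

From now on $y(t)$ denotes the solution given by Proposition \ref{WP}. The bounds \eqref{ole} make all boundary terms at $x=-\infty$ vanish in the computations below. Since $U_xy=(AB)_x$, along any characteristic $q$ we have
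\begin{equation}\label{flux}
\frac d{dt}\int_{-\infty}^{q(t)}y\,dx=-(\kappa AB)(t,q(t))+\int_{-\infty}^{q(t)}\kappa'AB\,dx\le0 .
\end{equation}
The first term is the flux of \cite{Mol}. The second one is due to the curvature, and it has the same sign.

\section{Monotonicity results}\label{sec3}
\subsection{Almost monotonicity of the energy at the left}
Applying $\K$ to \eqref{eq} and using $y=A_x+A$, we get
$$
A_t=-\kappa Uy+\kappa A^2+P,\qquad P=\K\bigl((\kappa-\kappa')A^2\bigr).
$$
Together with \eqref{AB}, this yields the local conservation of energy
\begin{equation}\label{energy}
(A^2)_t+\bigl(U(\kappa A^2+P)\bigr)_x=0 .
\end{equation}
The following lemma is a variant of the monotonicity formulas of \cite{MM} and \cite{Mol}. The point is that the error is multiplicative. We set $\Psi(x)=\max(1-e^{x/2},0)$.

\begin{lemma}\label{almost}
There exists $\varepsilon_0=\varepsilon_0(d)>0$ with the following property. Let $\sigma>0$, $t_0\ge0$, and let $\xi:[t_0,+\infty[\to[1,+\infty[$ satisfy $\frac d{dt}Z(\xi)=\sigma$. Assume that $U(t,x)\le\varepsilon_0\sigma$ for $t\ge t_0$ and $x\le\xi(t)$. Then $\mathcal I(t)=\int\Psi(x-\xi(t))A^2\,dx$ satisfies
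$$
\mathcal I(t)\ge\mathcal I(t_0)\exp\Bigl(-\frac C\sigma\int_{\xi(t_0)}^{\infty}\frac{e^{-x/4}}{\kappa(x)}\,dx\Bigr),\qquad t\ge t_0 .
$$
\end{lemma}

\begin{proof}
Let $\psi=\frac12e^{(x-\xi)/2}{\bf 1}_{x<\xi}$. Since $\dot\xi=\sigma\kappa(\xi)$ and $\kappa-\kappa'\le2\kappa$, \eqref{energy} gives
$$
\dot{\mathcal I}\ge\int_{-\infty}^\xi A^2\bigl[\sigma\kappa(\xi)\psi-\kappa\psi U-2\kappa\,\K^*(\psi U)\bigr]dx .
$$
On $[\xi/2,\xi]$ we have $\K^*(\psi U)\le2\varepsilon_0\sigma\psi$ and, by Lemma \ref{kappa}, $\kappa\le C_d\,\kappa(\xi)$. So the bracket is nonnegative there if $\varepsilon_0=1/(5C_d)$.

On $]-\infty,\xi/2]$ the bracket is at least $-Ce^{-\xi/4}$. Indeed $\kappa\psi U\le Ce^{-\xi/4}$ by \eqref{ole}. For $0\le x\le\xi/2$ we have $\kappa\,\K^*(\psi U)\le C\psi\le Ce^{-\xi/4}$. For $x\le0$ we have $e^x\kappa\le\kappa(0)$, and hence
$$
\kappa\,\K^*(\psi U)\le C\int_\R\min(1,e^{-x'})\,e^{(x'-\xi)/2}dx'\le Ce^{-\xi/2}.
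$$
As $\Psi(x-\xi)\ge1-e^{-1/4}$ for $x\le\xi/2$, we obtain $\dot{\mathcal I}\ge-Ce^{-\xi/4}\mathcal I$. It remains to integrate, with $dt=d\xi/(\sigma\kappa(\xi))$.
\end{proof}

\begin{corollary}\label{tight}
There exists $C_0>0$ such that $\int_{\{Z\ge C_0t\}}A^2\,dx\to0$ as $t\to+\infty$.
\end{corollary}

\begin{proof}
We may assume $E>0$. Apply the lemma with $\sigma=\sqrt E/\varepsilon_0$ and $t_0=0$. As $\xi(0)\to+\infty$, the lower bound tends to $E/2=\int A^2$. So the integral of $A^2$ over $\{Z\ge Z(\xi(0))+\sigma t\}$ tends to zero as $\xi(0)\to+\infty$, uniformly in $t$. We take $C_0=2\sigma$.
\end{proof}

\subsection{A family of Lyapunov functionals}
\begin{lemma}\label{ric}
For $y\in\Y$ there are unique bounded nonnegative functions $\gamma$ and $\tg$ such that, in the sense of distributions,
\begin{equation}\label{riccati}
\gamma_x+\gamma+\gamma^2=y,\qquad -\tg_x+\tg+\tg^2=y .
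\end{equation}
They satisfy
\begin{equation}\label{ab}
\alpha:=A-\gamma=\K(\gamma^2)\ge0,\qquad \beta:=B-\tg=\K^*(\tg^2)\ge0 .
\end{equation}
If $y_n\to y$ vaguely and $E(y_n)$ is bounded, then $U_n\to U$ locally uniformly, and $A_n,B_n,\gamma_n,\tg_n$ converge boundedly a.e. to $A,B,\gamma,\tg$.
\end{lemma}

\begin{proof}
By symmetry we consider only $\gamma$. If $\gamma$ is a bounded solution, then $\alpha$ is bounded and $\alpha_x+\alpha=\gamma^2$, which gives \eqref{ab}. The difference $f$ of two nonnegative solutions is bounded and solves $f_x+(1+\gamma_1+\gamma_2)f=0$, so it vanishes. If $y$ is continuous, the solution of the ODE on $[-L,+\infty[$ with $\gamma(-L)=0$ stays between $0$ and $A$ and increases with $L$. Its limit is a solution on $\R$.

Now let $y_n\to y$ vaguely with bounded energy. The masses of unit intervals are uniformly bounded, because $U_n$ is. This gives the convergence of $U_n$, $A_n$ and $B_n$. The functions $\alpha_n$ are bounded and uniformly Lipschitz, and for any locally uniform limit $\alpha$ the function $A-\alpha$ is a bounded nonnegative solution of the first equation in \eqref{riccati}. Applied to mollifications of $y$, this proves existence in general. By uniqueness it also proves the convergence of $\gamma_n$.
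\end{proof}

For $y\in\Y$ we define $\rho=(1+\gamma+\tg)^{-1}$ and
\begin{equation}\label{defs}
\D(y)=\int_\R\gamma^2dx,\qquad J=U\gamma^2+(B+\gamma)\alpha,\qquad W=\rho\,(\alpha\beta+A\gamma\beta+B\tg\alpha).
\end{equation}
By \eqref{ab},
\begin{equation}\label{elem}
\int\alpha=\D(y)\le\tfrac12E(y),\qquad 0\le J\le U(\gamma^2+\alpha),\qquad W\ge0 .
\end{equation}
If $\alpha(x)=0$, then $\gamma$ and $A$ vanish on $]-\infty,x[$, and so does $y$. The same holds for $\beta$ on the right. Hence $\D(y)>0$ for $y\ne0$, and
\begin{equation}\label{Wzero}
W=0\ \text{a.e.}\quad\Longrightarrow\quad\text{the support of $y$ has at most one point.}
\end{equation}
For $y=c\,\delta_0$ we have $\gamma=0$ on $\{x<0\}$. On $\{x>0\}$ we have $A=ce^{-x}$, $\gamma=A/(1+c-A)$ and $\alpha=(c-A)\gamma$. Therefore
\begin{equation}\label{dirac}
\D(c\,\delta_0)=\Lambda(c):=c-\log(1+c),\qquad J=c\,\gamma^2 .
\end{equation}

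The following identity, proved in Appendix \ref{app2}, is the heart of this section.

\begin{proposition}\label{local}
Let $S=\gamma^2-\alpha-2A\gamma-U\gamma^2$, and let $Q$ be the bounded solution of $Q_x+(1+2\gamma)Q=\kappa'S$. Along the solution $y(t)$,
\begin{equation}\label{law}
(\gamma^2)_t+\bigl(\kappa J+(1-\rho)Q\bigr)_x=\kappa'\,W .
\end{equation}
\end{proposition}

Here $|S|\le CU$, so $\kappa'S$ is bounded by \eqref{ole}. For $\lambda>0$, a subscript $\lambda$ indicates a quantity computed from the measure $\lambda y$. By scaling, \eqref{law} holds for these quantities with $\partial_t$ replaced by $\lambda\partial_t$. Integrating over $\R$ we get
\begin{equation}\label{lyap}
\frac d{dt}\D(\lambda y(t))=-\frac1\lambda\int_\R|\kappa'|\,W_\lambda\,dx\le0 .
\end{equation}
Thus the right-hand side belongs to $L^1(\R_+)$, and $\D_\infty(\lambda)=\lim_{t\to+\infty}\D(\lambda y(t))$ exists. A first consequence is that no energy is carried by waves of small amplitude.

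\begin{corollary}\label{norad}
$\displaystyle\lim_{\varepsilon\to0}\ \sup_{t\ge0}\int_{\{U(t)\le\varepsilon\}}A^2\,dx=0$.
\end{corollary}

\begin{proof}
Where $U\le\varepsilon$ we have $\lambda^2A^2-\gamma_\lambda^2=(\lambda A+\gamma_\lambda)\alpha_\lambda\le2\lambda\varepsilon\alpha_\lambda$. By \eqref{elem} and \eqref{lyap},
$$
\int_{\{U(t)\le\varepsilon\}}A^2\,dx\le\lambda^{-2}\D(\lambda y(0))+\lambda\varepsilon E .
$$
At $t=0$, \eqref{riccati} gives $\gamma_\lambda^2\le\lambda\|y(0)\|_{L^\infty}$, since otherwise $\gamma_\lambda$ would be unbounded at $-\infty$. Also $\gamma_\lambda/\lambda\le A\in L^2$. By dominated convergence $\lambda^{-2}\D(\lambda y(0))\to0$ as $\lambda\to\infty$. We conclude by taking $\lambda=\varepsilon^{-1/2}$.
\end{proof}

Next we localize \eqref{lyap} in the variable $\zeta=Z(x)/t$.

\begin{corollary}\label{weighted}
Let $\lambda>0$, and let $\chi\in C^1(\R_+)$ be constant near infinity. As $t\to+\infty$,
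\begin{equation}\label{wei}
\frac d{dt}\int\chi(\zeta)\gamma_\lambda^2\,dx=\frac1t\int\chi'(\zeta)\Bigl(\frac{J_\lambda}\lambda-\zeta\gamma_\lambda^2\Bigr)dx+o\Bigl(\frac1t\Bigr)+\ell(t),\qquad \ell\in L^1 .
\end{equation}
\end{corollary}

\begin{proof}
We multiply \eqref{law} by $\chi(\zeta)$, use $\zeta_x=1/(t\kappa)$, and set $\ell=\lambda^{-1}\int\chi(\zeta)\kappa'W_\lambda$. It remains to show that $\int(1-\rho_\lambda)|Q_\lambda|\kappa^{-1}dx\to0$. We have $0\le1-\rho_\lambda\le\min(1,\lambda U)$, $\|S_\lambda\|_{L^1}\le C$, and
$$
\frac{|Q_\lambda(x)|}{\kappa(x)}\le\int_{-\infty}^xG(x,x')|S_\lambda(x')|\,dx',\qquad G(x,x')=\frac{e^{x'}|\kappa'(x')|}{e^x\kappa(x)} .
$$
Fix $L$ large. By Lemma \ref{kappa}, $G\le1$ for $x'\le x$. So by \eqref{ole} the region $x\le L$ contributes at most $Ce^L/t$.

On $[L/2,+\infty[$ we have $|\kappa'|/\kappa\le C/L\le1/2$. Hence, for $x\ge\max(L,x')$,
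$$
G\le CL^{-1}e^{-(x-x')/2}\ \text{ if }x'\ge L/2,\qquad G\le e^{-(x-L/2)/2}\ \text{ if }x'\le L/2 .
$$
By Fubini's theorem the region $x\ge L$ contributes at most $C/L$. We let $t\to\infty$ and then $L\to\infty$.
\end{proof}

\section{Liouville results}\label{sec4}
\subsection{Proof of Theorem \ref{liouville}}
By \eqref{isoloc} and \eqref{Z}, there is $\sigma>0$ such that, if $Z(\xi(t))=\sigma t$,
\begin{equation}\label{hyp}
\|U(t)\|_{H^1(x<\xi(t))}\to0\quad\text{as }t\to+\infty .
\end{equation}
We first show that the support of the momentum is bounded from below. By \eqref{hyp}, Lemma \ref{almost} applies from any sufficiently large initial time, and $\mathcal I(t)\to0$. Hence $\mathcal I(t)=0$ for all large $t$, say $t\ge t_0$. This means that
\begin{equation}\label{supp}
\operatorname{supp}y(t)\subset[\xi(t),+\infty[\,,\qquad t\ge t_0 .
\end{equation}

Assume that $u\not\equiv0$, and let $z_-=\min\operatorname{supp}y(t_0)$. Let $q(t,z)$ be the characteristic with $q(t_0,z)=z$. Since the support is transported, \eqref{supp} gives $q(t,z)\ge\xi(t)$ for $z\ge z_-$ and $t\ge t_0$. As $y(t_0)$ is a continuous function, we can choose $z_+>z_-$ such that $\int_{-\infty}^{z_+}y(t_0)\le\sigma/4$. By \eqref{flux},
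$$
A(t,q(t,z))\le\int_{-\infty}^{q(t,z_+)}y(t)\,dx\le\frac\sigma4,\qquad z\in[z_-,z_+],\ t\ge t_0 .
$$
For these $z$, using $U_x=U-2A$ and $\kappa(q)\le\kappa(\xi)$, we get
$$
\partial_t\log\frac{q_z}{\kappa(q)}=\kappa U_x=q_t-2\kappa A\ge q_t-\frac\sigma2\kappa(\xi)=q_t-\frac{\dot\xi}2 .
$$
Hence $q_z/\kappa(q)\ge C^{-1}e^{q-\xi/2}\ge C^{-1}e^{\xi/2}$. Integrating in $z$,
$$
Z(q(t,z_+))-Z(q(t,z_-))\ge C^{-1}e^{\xi(t)/2}.
$$
The left-hand side is $O(t)$, because $\partial_tZ(q)=U\le\sqrt E$. But $\xi(t)$ grows like $t^{2/(d+1)}$, which is a contradiction. \qed

\subsection{Characterization of the families of identical peakons}
For $y\in\Y$ let $M(y)=y(\R)\in[0,+\infty]$ and
$$
F(y)=3\int UA^2\,dx=\frac34\int(U^3+UU_x^2)\,dx .
$$
We first read $E$, $F$ and $M$ off the function $\lambda\mapsto\D(\lambda y)$. By \eqref{AB} and \eqref{ab}, $2\int A\alpha=\int U\gamma^2$. Expanding $\gamma^2=(A-\alpha)^2$, we obtain
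$$
\D(y)-\tfrac12E(y)+\tfrac13F(y)=\int U(A+\gamma)\alpha+\int\alpha^2 .
$$
Since $\gamma\le A\le U\le\sqrt{E(y)}$ and $\alpha\le\sup\gamma^2$, \eqref{elem} gives, after replacing $y$ by $\lambda y$,
\begin{equation}\label{small}
0\le\D(\lambda y)-\frac{\lambda^2}2E(y)+\frac{\lambda^3}3F(y)\le\frac32\lambda^4E(y)^2 .
\end{equation}
Testing \eqref{riccati} against $f\in C_c^1(\R)$ with $0\le f\le1$ gives
$$
\lambda\int f\,dy\le\D(\lambda y)+\|f-f'\|_{L^2}\,\D(\lambda y)^{1/2},
$$
and therefore
\begin{equation}\label{large}
M(y)\le\liminf_{\lambda\to+\infty}\lambda^{-1}\D(\lambda y).
\end{equation}

\begin{proposition}\label{rigid}
Let $(y^k)$ be a finite or countable family of nonzero elements of $\Y$ with $\sum_kE(y^k)<\infty$. Assume that for some $c>0$ and some integer $N\ge1$,
$$
\sum_k\D(\lambda y^k)=N\Lambda(\lambda c)\qquad\text{for all }\lambda>0 .
$$
Then the family consists of exactly $N$ Dirac masses, each of weight $c$.
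\end{proposition}

\begin{proof}
By \eqref{small}, \eqref{large} and Fatou's lemma,
$$
\sum_kE(y^k)=Nc^2,\qquad\sum_kF(y^k)=Nc^3,\qquad\sum_kM(y^k)\le Nc .
$$
For $y\in\Y$, writing $y=A_x+A$ and integrating by parts,
$$
\int U^2dy=\int UA\,(U-2U_x)\,dx=F(y)-\int UAB\,dx .
$$
Consequently
$$
\sum_k\Bigl[\int(U^k-c)^2dy^k+\int U^kA^kB^k\,dx\Bigr]=\sum_k\bigl[F-2cE+c^2M\bigr](y^k)\le0 .
$$
So the flux $A^kB^k$ vanishes, and $y^k$ is a Dirac mass. Its weight is the value of $U^k$ on its support, which is $c$. The identity for the energies shows that there are $N$ of them.
\end{proof}

\section{Resolution into a train of peakons}\label{sec5}
In this section $u_0\in Y_+\setminus\{0\}$, and $C_0$ is the constant of Corollary \ref{tight}.

\subsection{The asymptotic objects}
\begin{proposition}\label{profiles}
Let $t_n\to+\infty$. After extraction of a subsequence, there exist a finite or countable family of nonzero measures $y^k\in\Y$, points $x_n^k$ and numbers $\zeta_k\in[0,C_0]$ such that
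$$
y(t_n,\cdot+x_n^k)\to y^k\ \text{vaguely},\qquad x_n^k-x_n^l\to\pm\infty\ \ (k\ne l),\qquad Z(x_n^k+x)/t_n\to\zeta_k,
$$
the last convergence being locally uniform in $x$. Moreover, if $\mathcal Q$ is one of the densities $A^2$, $\gamma_\lambda^2$, $J_\lambda$, and $\chi\in C_b(\R_+)$, then
\begin{equation}\label{split}
\int\chi\Bigl(\frac{Z(x)}{t_n}\Bigr)\mathcal Q[y(t_n)]\,dx\longrightarrow\sum_k\chi(\zeta_k)\int\mathcal Q[y^k]\,dx .
\end{equation}
In particular $\sum_kE(y^k)=E$.
\end{proposition}

\begin{proof}
For each integer $i\ge1$, choose a maximal $2$-separated subset of $\{U(t_n)\ge1/i\}$. Since $|U_x|\le U$ and $\int U^2\le2E$, it has at most $Ci^2$ points. By a diagonal extraction, we may assume that for each $i$ the number of points is eventually constant, and that the difference of any two of the resulting sequences of points converges in $[-\infty,+\infty]$. We keep one sequence $x_n^k$ in each class of sequences at bounded distance from each other, and we extract vague limits $y^k$. They belong to $\Y$, and they are nonzero by Lemma \ref{ric}.

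By \eqref{ole}, $x_n^k\to+\infty$. Hence $Z(x_n^k+x)/Z(x_n^k)\to1$ locally uniformly in $x$. By Corollary \ref{tight}, $\limsup Z(x_n^k)/t_n\le C_0$, and a last extraction provides the $\zeta_k$.

By construction, for each $\varepsilon>0$ there are $L$ and a finite set of indices $k$ such that, for large $n$, $U(t_n)\le\varepsilon$ outside the intervals $[x_n^k-L,x_n^k+L]$. We may enlarge $L$ and the finite set at will. These intervals are eventually disjoint, and on each of them we pass to the limit by Lemma \ref{ric}. The integral of $\mathcal Q$ over $\{U(t_n)\le\varepsilon\}$ tends to zero with $\varepsilon$, uniformly in $n$. This follows from Corollary \ref{norad} for $A^2$ and for $\gamma_\lambda^2\le\lambda^2A^2$, and from \eqref{elem} for $J_\lambda$. Thus \eqref{split} holds.
\end{proof}

We call the $y^k$ the \emph{profiles} of the sequence. Our goal is to show that they are always the same Dirac masses, and that $\zeta_k$ is the weight of $y^k$.

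\subsection{Convergence of the amplitudes}
By \eqref{lyap} with $\lambda=1$ and \eqref{Z}, the function $g(t)=\int_{\{Z\le(C_0+1)t\}}W\,dx$ satisfies
\begin{equation}\label{mora}
\int_1^\infty g(t)\,\frac{dt}t<\infty .
\end{equation}
We say that a sequence $t_n\to+\infty$ is \emph{good} if $g(t_n)\to0$. We will use two consequences of \eqref{mora}.
\begin{itemize}
\item[(a)] For every sequence $t_n\to+\infty$ there is a good sequence $t_n'$ with $t_n'/t_n\to1$.
\item[(b)] If $h$ is bounded and measurable, and $h(t_n)\to h_\infty$ along every good sequence, then $i\,t^{-i}\int_1^t\tau^{i-1}h(\tau)\,d\tau\to h_\infty$ for $i=1,2$.
\end{itemize}
For (a), take $\varepsilon_n\to0$ with $\varepsilon_n^2>\int_{t_n}^\infty g\,dt/t$, and pick $t_n'\in[t_n,e^{\varepsilon_n}t_n]$ with $g(t_n')\le\varepsilon_n$. For (b), note that for each $\varepsilon>0$ the set $\{|h-h_\infty|>\varepsilon\}$ is contained, up to a bounded set, in $\{g>\varepsilon'\}$ for some $\varepsilon'>0$. It therefore has finite measure for $dt/t$.

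We also need the following fact. Let $p_k>0$ with $\sum p_k^2<\infty$, and let $(b_k)$ be bounded. Then
\begin{equation}\label{indep}
\sum_kb_k\Lambda(\lambda p_k)=0\ \text{ for all }\lambda>0\quad\Longrightarrow\quad\sum_{k:\,p_k=c}b_k=0\ \text{ for all }c>0 .
\end{equation}
Indeed, by differentiation the meromorphic function $\sum_kb_kp_k^2/(1+\lambda p_k)$ vanishes, and so does its residue at $\lambda=-1/c$.

Consider a good sequence. By Lemma \ref{ric} and Fatou's lemma, $W[y^k]=0$ a.e. for each profile. By \eqref{Wzero}, $y^k$ is a Dirac mass, of weight $p_k$ say. By \eqref{split} and \eqref{dirac},
$$
\sum_kp_k^2=E,\qquad \sum_k\Lambda(\lambda p_k)=\D_\infty(\lambda)\quad\text{for all }\lambda>0 .
$$
By \eqref{indep} with $b_k=\pm1$, the weights and their multiplicities are the same for all good sequences. We list them as $c_1\ge c_2\ge\dots$. At this stage the list may be finite. We index the profiles of a good sequence accordingly, so that
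\begin{equation}\label{Dinf}
\sum_jc_j^2=E,\qquad\D_\infty(\lambda)=\sum_j\Lambda(\lambda c_j).
\end{equation}

\subsection{Convergence of the speeds}\label{speeds}
\begin{lemma}\label{speed}
Along every good sequence, $\zeta_j=c_j$ for all $j$.
\end{lemma}

\begin{proof}
For $i=1,2$, let $\chi_i\in C^1(\R_+)$ be constant near infinity and equal to $\zeta^i$ on $[0,C_0]$. Set
$$
\mathcal M_i(t)=\int\chi_i(\zeta)\gamma_\lambda^2\,dx,\qquad h_i(t)=\frac1\lambda\int\chi_i'(\zeta)J_\lambda\,dx .
$$
The function $h_i$ is bounded by \eqref{elem}. Since $i\chi_i-\zeta\chi_i'$ is bounded and vanishes on $[0,C_0]$, Corollaries \ref{tight} and \ref{weighted} give
$$
\frac d{dt}\bigl(t^i\mathcal M_i\bigr)=t^{i-1}\bigl(h_i(t)+o(1)\bigr)+t^i\ell(t),\qquad\ell\in L^1 .
$$
Hence
\begin{equation}\label{ces}
\mathcal M_i(t)=t^{-i}\int_1^t\tau^{i-1}h_i(\tau)\,d\tau+o(1).
\end{equation}
Along a good sequence, after extraction, \eqref{split} and \eqref{dirac} give
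\begin{equation}\label{lims}
\mathcal M_i(t_n)\to\sum_j\zeta_j^i\,\Lambda(\lambda c_j),\qquad h_i(t_n)\to i\sum_j\zeta_j^{i-1}c_j\,\Lambda(\lambda c_j).
\end{equation}

For $i=1$, the second limit does not depend on the sequence. By (b) and \eqref{ces}, $\mathcal M_1(t)\to\sum_jc_j\Lambda(\lambda c_j)$. Comparing with the first limit in \eqref{lims}, for all $\lambda$, and using \eqref{indep}, we obtain
\begin{equation}\label{mean}
\sum_{j:\,c_j=c}(\zeta_j-c)=0\qquad\text{for every }c>0 .
\end{equation}

Now take $i=2$ and $\lambda=1$. By \eqref{mean}, $\sum_j\zeta_jc_j\Lambda(c_j)=\sum_jc_j^2\Lambda(c_j)$. So the limit of $h_2$ along good sequences is again independent of the sequence, and $\mathcal M_2(t)\to\sum_jc_j^2\Lambda(c_j)$. By \eqref{lims}, $\sum_j\zeta_j^2\Lambda(c_j)=\sum_jc_j^2\Lambda(c_j)$. These two identities give $\sum_j(\zeta_j-c_j)^2\Lambda(c_j)=0$.
\end{proof}

We can now remove the restriction to good sequences.

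\begin{proposition}\label{all}
For every sequence $t_n\to+\infty$, the profiles of Proposition \ref{profiles} can be indexed and translated so that $y^j=c_j\delta_0$, $\zeta_j=c_j$ and $x_n^j-x_n^{j+1}\to+\infty$ for all $j$.
\end{proposition}

\begin{proof}
Let $\chi$ be as in Corollary \ref{weighted}, and let $\mathcal M(t)=\int\chi(\zeta)\gamma_\lambda^2\,dx$. By Lemma \ref{speed}, $\mathcal M$ tends to $\sum_j\chi(c_j)\Lambda(\lambda c_j)$ along every good sequence. By \eqref{wei}, $|\dot{\mathcal M}|\le C/t+|\ell|$ for large $t$. So by (a), $\mathcal M(t)$ has the same limit as $t\to+\infty$. Comparing with \eqref{split}, the profiles of an arbitrary sequence satisfy
$$
\sum_k\D(\lambda y^k)\,\delta_{\zeta_k}=\sum_j\Lambda(\lambda c_j)\,\delta_{c_j}\qquad\text{for all }\lambda>0,
$$
as finite measures on $\R_+$. Since $\D(\lambda y^k)>0$, each $\zeta_k$ is one of the $c_j$. If $c$ occurs $N$ times in the list $(c_j)$, Proposition \ref{rigid} shows that the profiles with $\zeta_k=c$ are $N$ Dirac masses of weight $c$. We center them at the origin by shifting $x_n^k$, and we order them by decreasing position. Profiles with different weights are already ordered, because $Z(x_n^j)/t_n\to c_j$.
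\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
The density $e=\frac12(U^2+U_x^2)$ is positive, has integral $E$, and depends continuously on $t$ in $L^1$. We can therefore define continuous functions $x_1(t)>x_2(t)>\dots$ by
$$
\int_{x_j(t)}^\infty e(t,x)\,dx=c_1^2+\dots+c_{j-1}^2+\tfrac12c_j^2,
$$
and we set $r_j=\theta^{-1}(x_j)$.

Let $t_n\to+\infty$, and extract a subsequence as in Proposition \ref{all}. We have $\frac12\langle U,e^{-|\cdot-z|}\rangle_{H^1}=U(z)$ and $U(t_n,x_n^j)\to c_j$. Hence, for any $N$ not exceeding the length of the list,
\begin{equation}\label{pyth}
\frac12\Bigl\|U(t_n)-\sum_{j\le N}c_je^{-|\cdot-x_n^j|}\Bigr\|_{H^1}^2\longrightarrow E-\sum_{j\le N}c_j^2=\sum_{j>N}c_j^2 .
\end{equation}
The right-hand side can be made arbitrarily small. It follows that for every $j$ and every $z\in\R$,
$$
\int_{x_n^j+z}^\infty e(t_n,x)\,dx\longrightarrow c_1^2+\dots+c_{j-1}^2+c_j^2\int_z^\infty e^{-2|x|}dx .
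$$
Thus $x_j(t_n)-x_n^j\to0$, and we may replace $x_n^j$ by $x_j(t_n)$ in \eqref{pyth}. Since the sequence $t_n$ was arbitrary, \eqref{iso} yields \eqref{res}. We also get $Z(x_j(t))/t\to c_j$ and $x_j-x_{j+1}\to+\infty$, which give \eqref{radii} by \eqref{Z} and Lemma \ref{kappa}.

Suppose finally that the list $(c_j)$ is finite, of length $N$. Then the limit in \eqref{res} is zero. By \eqref{radii}, $u$ satisfies the hypothesis of Theorem \ref{liouville} for small $\vartheta$. So $u\equiv0$, a contradiction. Hence the list is infinite. The last assertion of the theorem follows from \eqref{res} by a diagonal argument. \qed

\section{Asymptotic stability of the spherical peakon}\label{sec6}
We prove Theorem \ref{stab}. In this section the constants are absolute. By scaling we may assume that $c=1$.

Since $E$ is conserved, letting $\lambda\to0$ in \eqref{small} and using \eqref{lyap} and \eqref{Dinf}, we obtain
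\begin{equation}\label{Fmono}
F(y(t))\ge F(y(0))\quad\text{for }t\ge0,\qquad\sum_jc_j^3\ge F(y(0)).
\end{equation}
The functionals $E$ and $F$ are translation invariant and Lipschitz on bounded sets of $H^1(\R)$, and both equal $1$ at $U=e^{-|\cdot|}$. By \eqref{iso}, it follows that $|E-1|+|F(y(0))-1|\le C\eta$.

We use the inequality of Constantin and Strauss \cite{CS}: for $U\in H^1(\R)$ with maximum $U_*$,
$$
\int(U^3+UU_x^2)\le U_*\int(U^2+U_x^2)-\tfrac23U_*^3 .
$$
In our notation it reads $F\le\frac32U_*E-\frac12U_*^3$. Together with \eqref{Fmono} it gives, for all $t\ge0$,
$$
\bigl(\sqrt E-U_*\bigr)^2\bigl(\sqrt E+\tfrac12U_*\bigr)\le E^{3/2}-F(y(t))\le C\eta .
$$
If $U(t)$ attains its maximum at $z$, then
$$
\tfrac12\|U(t)-e^{-|\cdot-z|}\|_{H^1}^2=E+1-2U_*\le C\sqrt\eta .
$$
By \eqref{iso}, this is the orbital stability.

Next, \eqref{Fmono} gives $c_1E\ge F(y(0))$, while $c_1^2+c_2^2\le E$. Hence $|c_1-1|\le C\eta$ and $c_2\le C\sqrt\eta$. For $\eta_0$ small, \eqref{radii} shows that $r_j(t)\le r_1(t)/4$ for all $j\ge2$ and large $t$. By \eqref{isoloc}, each $\Phi_{r_j(t)}$ with $j\ge2$ then tends to zero in $H^1(|X|>r_1(t)/2)$. We conclude by letting $N\to\infty$ in \eqref{res}. \qed

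\section{Appendix}
\subsection{Proof of Lemma \ref{kappa}}\label{app1}
We use standard facts from \cite[Chapter 10]{NIST}. We have
$$
\kappa=\tfrac12\bigl(r^\nu I_\nu\cdot r^\nu K_\nu\bigr)^{-1/2},\qquad e^x\kappa=(2r^\nu K_\nu)^{-1},
$$
and $r^\nu K_\nu$ has a positive finite limit at $r=0$. The relations $(r^\nu I_\nu)'=r^\nu I_{\nu-1}$, $(r^\nu K_\nu)'=-r^\nu K_{\nu-1}$ and $r(I_{\nu-1}K_\nu+I_\nu K_{\nu-1})=1$ give
$$
-\frac{\kappa'}\kappa=r\,(I_{\nu-1}K_\nu-I_\nu K_{\nu-1})=1-2rI_\nu K_{\nu-1}.
$$
This quantity is less than $1$, and it tends to $1$ as $r\to0$. It is positive because $\nu\ge1$, so that $I_{\nu-1}>I_\nu$ and $K_\nu>K_{\nu-1}$. The behavior at infinity follows from $I_\nu K_\nu\sim1/(2r)$ and
$$
\frac{I_{\nu-1}}{I_\nu}=1+\frac ar+O(r^{-2}),\qquad \frac{K_{\nu-1}}{K_\nu}=1-\frac ar+O(r^{-2}).
$$

\subsection{Proof of Proposition \ref{local}}\label{app2}
Let $\mathcal L=\partial_x+1+2\gamma$. Since $y\in C^1(\R_+;L^2)$, taking difference quotients in \eqref{riccati} shows that $\gamma\in C^1(\R_+;H^1)$, with $\mathcal L\gamma_t=y_t$. Also $\mathcal L\gamma_x=y_x$. Set
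$$
T=U\gamma+\alpha=U\gamma+A-\gamma .
$$
We claim that
\begin{gather}
T_x=Uy+S,\qquad \mathcal LT_x=Uy_x+2U_xy,\qquad J_x=2\gamma T_x,\label{id1}\\
-(1-\rho)_x+(1+2\gamma)(1-\rho)=2\gamma,\qquad J+(1-\rho)S=W.\label{id2}
\end{gather}

The first identity follows from \eqref{AB}, \eqref{riccati} and $\alpha_x=\gamma^2-\alpha$. The second follows from $\mathcal L\gamma_x=y_x$ and
\begin{align*}
\mathcal L\bigl((U\gamma)_x\bigr)&=Uy_x+2U_xy+\gamma(U_{xx}-U_x),\\
\mathcal LA_x&=y_x+2\gamma A_x=y_x+\gamma(U_x-U_{xx}).
\end{align*}
For the third we use $(B+\gamma)_x=B-\gamma-\gamma^2$, which gives
\begin{align*}
J_x&=U_x\gamma^2+2U\gamma\gamma_x-2\gamma\alpha+\gamma^2(B+\gamma-\alpha),\\
2\gamma T_x&=2U_x\gamma^2+2U\gamma\gamma_x-2\gamma\alpha+2\gamma^3 .
\end{align*}
The difference is $\gamma^2(B-A-U_x)=0$. The first identity of \eqref{id2} follows from $\rho_x=\rho(\gamma-\tg)$, which is a consequence of \eqref{riccati}. Finally $J+S=(B-1)\alpha-A\gamma$, so that
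\begin{align*}
\rho^{-1}\bigl(J+(1-\rho)S\bigr)&=J+(\gamma+\tg)(J+S)\\
&=B\gamma(\gamma+\alpha)-A\gamma\tg+(B-\tg)\alpha+B\tg\alpha\\
&=A\gamma\beta+\alpha\beta+B\tg\alpha .
\end{align*}
This proves the claim.

By \eqref{eq} and \eqref{id1},
$$
\mathcal L(\gamma_t+\kappa T_x)=y_t+\kappa(Uy_x+2U_xy)+\kappa'(Uy+S)=\kappa'S .
$$
The function $\gamma_t+\kappa T_x$ is bounded, by \eqref{ole} and because $|T_x|\le U(y+C)$. So it equals $Q$. By \eqref{id2},
$$
2\gamma Q=(1-\rho)\mathcal LQ-\bigl((1-\rho)Q\bigr)_x .
$$
Therefore
$$
(\gamma^2)_t=2\gamma Q-\kappa J_x=-\bigl(\kappa J+(1-\rho)Q\bigr)_x+\kappa'\bigl(J+(1-\rho)S\bigr),
$$
which is \eqref{law}.

\begin{thebibliography}{99}
\bibitem{BPV} M. Bauer, S. C. Preston and J. Valletta, \emph{Liouville comparison theory for breakdown of Euler-Arnold equations}, arXiv:2306.09748.
\bibitem{CH} R. Camassa and D. D. Holm, \emph{An integrable shallow water equation with peaked solitons}, Phys. Rev. Lett. 71 (1993), 1661--1664.
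\bibitem{ChL} D. Chae and J.-G. Liu, \emph{Blow-up, zero $\alpha$ limit and the Liouville type theorem for the Euler-Poincar\'e equations}, Comm. Math. Phys. 314 (2012), 671--687.
\bibitem{CS} A. Constantin and W. Strauss, \emph{Stability of peakons}, Comm. Pure Appl. Math. 53 (2000), 603--610.
\bibitem{Der} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. 138 (1993), 427--476.
\bibitem{ET} J. Eckhardt and G. Teschl, \emph{On the isospectral problem of the dispersionless Camassa-Holm equation}, Adv. Math. 235 (2013), 469--495.
\bibitem{FS} M. Fisher and J. Schiff, \emph{The Camassa Holm equation: conserved quantities and the initial value problem}, Phys. Lett. A 259 (1999), 371--376.
\bibitem{HM} D. D. Holm and J. E. Marsden, \emph{Momentum maps and measure-valued solutions (peakons, filaments, and sheets) for the EPDiff equation}, in The breadth of symplectic and Poisson geometry, Progr. Math. 232, Birkh\"auser, 2005, 203--235.
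\bibitem{HMR} D. D. Holm, J. E. Marsden and T. S. Ratiu, \emph{The Euler-Poincar\'e equations and semidirect products with applications to continuum theories}, Adv. Math. 137 (1998), 1--81.
\bibitem{HPS} D. D. Holm, V. Putkaradze and S. N. Stechmann, \emph{Rotating concentric circular peakons}, Nonlinearity 17 (2004), 2163--2186.
\bibitem{HS} D. D. Holm and M. F. Staley, \emph{Wave structure and nonlinear balances in a family of evolutionary PDEs}, SIAM J. Appl. Dyn. Syst. 2 (2003), 323--380.
\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019), 249--305.
\bibitem{LYZ} D. Li, X. Yu and Z. Zhai, \emph{On the Euler-Poincar\'e equation with non-zero dispersion}, Arch. Ration. Mech. Anal. 210 (2013), 955--974.
\bibitem{LYZh} W. Luo, Z. Yin and P. Zheng, \emph{Blow-up phenomena and ill-posedness for the 2D Euler-Poincar\'e equations}, arXiv:2611.29927.
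\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001), 219--254.
\bibitem{Mol} L. Molinet, \emph{A Liouville property with application to asymptotic stability for the Camassa-Holm equation}, Arch. Ration. Mech. Anal. 230 (2018), 185--230.
\bibitem{Mol2} L. Molinet, \emph{A rigidity result for the Holm-Staley $b$-family of equations with application to the asymptotic stability of the Degasperis-Procesi peakon}, Nonlinear Anal. Real World Appl. 50 (2019), 675--705.
\bibitem{NIST} F. W. J. Olver, D. W. Lozier, R. F. Boisvert and C. W. Clark (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.
\end{thebibliography}
\end{document}
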